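\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\oJ}{\overline J}
\newcommand{\oM}{\overline M}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\chr}{\operatorname{char}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
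\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{saynum}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Theta divisors of singular curves]%
{The Riemann singularity theorem and log canonical theta divisors
for singular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

\begin{saynum}
  We answer two questions about the theta divisor of a singular
  curve. The first is about multiplicities. Let $C$ be an integral
  projective curve of arithmetic genus $g$, let $\oJ$ be its
  compactified Jacobian in degree $g-1$, and let $\Theta\subset\oJ$ be
  the divisor of sheaves that have a section. For smooth $C$,
  Riemann's theorem says that $\Theta$ has multiplicity $h^0(I)$ at
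  $I$. Caporaso \cite{Cap09} asked what becomes of this for singular
  curves. Casalaina-Martin and Kass \cite{CMK12} found the answer for
  integral nodal curves, and for worse singularities they proposed the
  formula
  \begin{displaymath}
    \mult_I\Theta=h^0(I)\cdot\mult_I\oJ .
  \end{displaymath}
  We prove this formula for every integral curve, in any
  characteristic (corollary \ref{cor:cmk}). The singularities need not
  be planar, and $\oJ$ is not assumed to be reduced or irreducible. In
  fact we find the tangent cone and the Hilbert function of each of
  the schemes $W_d$, $d\le g-1$, in terms of those of the compactified
  Jacobian (theorem \ref{thm:kempf}). For smooth curves this is
  Kempf's theorem \cite{Kem73}.
\end{saynum}

\begin{saynum}
  The second question is whether the theta divisor is log canonical.
  For a principally polarized abelian variety over $\bC$ it is, by
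  Koll\'ar \cite[17.13]{Kol95}, and its components have rational
  singularities by Ein and Lazarsfeld \cite{EL97}. Alexeev
  \cite[3.10]{Ale96} extended Koll\'ar's theorem to stable
  quasiabelian pairs, which covers nodal curves \cite{Ale04}. His
  proof combines Nadel vanishing with translations by a semiabelian
  group. For a curve with a cusp or a tacnode, however, the
  generalized Jacobian $J$ has a unipotent part, and these results do
  not apply.

  We show that for every reduced curve, irreducible or not, the theta
  divisor in $J$ of any semistable sheaf is log canonical, in any
  characteristic. Its components are normal, and in characteristic $0$
  they have rational singularities (theorem \ref{thm:main}). The
  reason is that its tangent cones are given by sums of square-free
  monomials. As a consequence, in characteristic $0$ adding the theta
  divisor to a translation invariant (semi) log canonical pair leaves
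  it (semi) log canonical (theorem \ref{thm:pairs}).
\end{saynum}


\section{Definitions for theta divisors}
\label{sec:definitions}

\begin{saynum}\label{say:jacobian}
  We work over an algebraically closed field $k$, and points are
  closed points. A {\em curve\/} $C$ is connected, reduced and
  projective. We put $g=h^1(\cO_C)$ and denote the dualizing sheaf by
  $\omega$. The irreducible components of $C$ are $C_1,\dots,C_r$, and
  $U_i\subset C_i$ is the set of points at which $C$ is smooth. A {\em
  sheaf\/} $I$ on $C$ will always be coherent, torsion-free, and of
  rank $1$ on every component.

  The generalized Jacobian $J=\Pic^0C$ is a smooth connected group of
  dimension $g$. It parametrizes the line bundles of degree $0$ on
  every $C_i$, and we fix a Poincar\'e bundle $\cP$ on $C\times J$.
  Every line bundle comes from a divisor supported in the smooth
  locus. Hence $J$ is generated by the bundles $\cO(x-y)$ with $x,y$
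  in the same $U_i$.

  The tangent space of $J$ at $0$ is $T=H^1(\cO_C)=H^0(\omega)^*$. For
  $x\in U_i$ let $u_x\in T$ be the derivative at $y=x$ of the map
  $y\mapsto\cO(x-y)$, taken with respect to a local parameter. Up to a
  nonzero scalar, $u_x$ is the evaluation of sections of $\omega$ at
  $x$. Since $\omega$ is torsion-free, the vectors $u_x$ span $T$.
\end{saynum}

\begin{defn}\label{defn:W}
  Let $\cF$ be a flat family of sheaves on $C$ over a Noetherian
  $k$-scheme $S$, with Euler characteristic $\chi\le0$, and let
  $\pi:C\times S\to S$ be the projection. Let $F$ be the fiber at a
  $k$-point $s$. Near $s$ the cohomology of $\cF$ is computed, after
  any base change, by a matrix
  \begin{displaymath}
    M:\cO_S^{\,h^0(F)}\longrightarrow\cO_S^{\,h^1(F)}
  \end{displaymath}
  whose entries vanish at $s$. We call $M$ a {\em minimal matrix\/} at
  $s$. Its maximal minors generate the Fitting ideal
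  $\operatorname{Fitt}_{-\chi}(R^1\pi_*\cF)$. They define a closed
  subscheme $W(\cF)\subset S$, which is supported where $h^0\ne0$ and
  commutes with base change. If $\chi=0$ it is locally given by one
  equation, and we denote it by $\Theta(\cF)$.
\end{defn}

\begin{defn}
  For a sheaf $I$ with $\chi(I)=0$ we put
  $\Theta_I=\Theta(I\otimes\cP)\subset J$. We denote by $\theta_I$ its
  local equation at $0$, and by $m(I)$ the order of vanishing of
  $\theta_I$ there.
\end{defn}

The multiplicity of $\Theta_I$ at another point $L\in J$ is
$m(I\otimes L)$. Since $J$ is smooth and irreducible, either all these
numbers are finite or $\Theta_I=J$.

\begin{saynum}\label{say:linear}
  The linear part of a minimal matrix, evaluated on a tangent vector,
  is the map $H^0(F)\to H^1(F)$ given by the corresponding class in
  $\Ext^1(F,F)$. For the family $I\otimes\cP$ at $0$, this is the cup
  product with a vector of $T$. By duality
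  $H^1(I)^*=\Hom(I,\omega)$, so in this case the linear part is the
  matrix of the pairing
  \begin{displaymath}
    \mu_I:H^0(I)\otimes\Hom(I,\omega)\longrightarrow H^0(\omega)=T^*,
    \qquad s\otimes\varphi\mapsto\varphi(s).
  \end{displaymath}
\end{saynum}

\begin{defn}
  For a point $x$ of a scheme $X$ of finite type over $k$, we write
  \begin{displaymath}
    H_{X,x}(z)=\sum_{j\ge0}\dim(\fm_x^j/\fm_x^{j+1})\,z^j
    =\frac{Q(z)}{(1-z)^{\dim_xX}}.
  \end{displaymath}
  Here $Q$ is a polynomial, and the {\em multiplicity\/} of $X$ at $x$
  is $\mult_xX=Q(1)>0$. The {\em tangent cone\/} is
  $\Spec\gr\cO_{X,x}$.
\end{defn}

\begin{saynum}\label{say:inversion}
  For singularities of pairs we follow \cite{KM98}, except that we use
  log discrepancies. Thus a pair is log canonical if all log
  discrepancies are $\ge0$. Semi log canonical pairs are as in
  \cite[5.10]{Kol13}. In characteristic $0$ we need the following case
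  of inversion of adjunction \cite{Kaw07}. Let $X$ be smooth, let
  $X_0\subset X$ be a smooth divisor, and let $D\ge0$ be a divisor
  with no component in common with $X_0$. If $(X_0,D|_{X_0})$ is log
  canonical, then $(X,X_0+D)$ is log canonical near $X_0$.
\end{saynum}


\section{Multiplicities for integral curves}
\label{sec:multiplicities}

\begin{saynum}
  In this section $C$ is integral. By \cite{AK80}, the sheaves with
  $\chi=d+1-g$ have a fine projective moduli scheme $\oJ^d$, on which
  $J$ acts by tensor product. For $d\le g-1$ the universal sheaf
  defines a subscheme $W_d\subset\oJ^d$ as in \ref{defn:W}. The theta
  divisor is $\Theta=W_{g-1}$.
\end{saynum}

Little is known about the local rings of $\oJ^d$ in general, and we
will not need to know anything about them. We begin with two standard
facts on matrices.

\begin{saynum}\label{say:EN}
  Let $M$ be a $q\times p$ matrix over a ring $R$, with $1\le p\le q$,
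  and put $c=q-p+1$. The Eagon--Northcott complex \cite[A2H]{Eis05}
  \begin{displaymath}
    E(M):\quad 0\to E_c\to\dots\to E_1\to E_0=R
  \end{displaymath}
  consists of free modules whose ranks depend only on $p$ and $q$, and
  it commutes with any change of rings. The entries of $E_1\to E_0$
  are the maximal minors of $M$. The entries of the other
  differentials are universal linear forms in the entries of $M$.

  If $R$ is graded and the entries of $M$ have degree $1$, then $E(M)$
  is graded, with $E_i$ generated in degree $p+i-1$ for $i\ge1$. One
  has
  \begin{equation}\label{eq:numerator}
    1+\sum_{i=1}^c(-1)^i(\rk E_i)\,z^{p+i-1}
    =(1-z)^c\sum_{i=0}^{p-1}\binom{c-1+i}{i}z^i,
  \end{equation}
  as one sees from the banded matrix, for which $E(M)$ resolves
  $k[y_1,\dots,y_c]/(y_1,\dots,y_c)^p$. We call a complex {\em
  acyclic\/} if it has no homology in positive degrees.
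\end{saynum}

\begin{thm}[Kempf, Eisenbud; see {\cite[6.4]{Eis05}}]
  \label{thm:onegeneric}
  Let $M$ be a $q\times p$ matrix of linear forms in a polynomial ring
  over $k$, with $1\le p\le q$. Assume that $M$ is $1$-generic, i.e.\
  that $\varphi Ms\ne0$ for all nonzero constant row vectors $\varphi$
  and column vectors $s$. Then the maximal minors of $M$ generate a
  prime ideal of codimension $q-p+1$, and $E(M)$ is acyclic.
\end{thm}

\begin{lem}\label{lem:mu}
  If $C$ is integral, the matrix of $\mu_I$ is $1$-generic for every
  sheaf $I$.
\end{lem}
\begin{proof}
  Both $I$ and $\omega$ are torsion-free of rank $1$, so a nonzero
  homomorphism $\varphi:I\to\omega$ is injective.
\end{proof}

The lemma only concerns the directions along the orbit of $I$. The
group action makes this enough to control the whole tangent cone.

\begin{thm}\label{thm:kempf}
  Let $C$ be an integral curve, $d\le g-1$, and $x=[I]\in W_d$. Put
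  $p=h^0(I)$, $q=h^1(I)$ and $c=g-d=q-p+1$. Then
  \begin{enumerate}
  \item the tangent cone of $W_d$ at $x$ is cut out, as a subscheme of
    the tangent cone of $\oJ^d$, by the maximal minors of the matrix
    of linear forms
    \begin{displaymath}
      \Ext^1(I,I)\to\Hom\big(H^0(I),H^1(I)\big);
    \end{displaymath}
  \item $\displaystyle H_{W_d,x}(z)=H_{\oJ^d,x}(z)\cdot
    (1-z)^c\sum_{i=0}^{p-1}\binom{c-1+i}{i}z^i$;
  \item $\displaystyle\mult_xW_d=\binom{q}{p-1}\cdot\mult_x\oJ^d$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Let $(A,\fm)$ be the local ring of $\oJ^d$ at $x$, let $G=\gr A$,
  and let $G_+$ be the ideal of elements of positive degree. Let $M$
  be a minimal matrix of the universal sheaf at $x$. Its linear part
  $\oM$ is a matrix over $G$, the one that appears in (i).

  We first prove that $E(\oM)$ is acyclic. The associated graded ring
  of $J\times\oJ^d$ at $(0,x)$ is $k[T]\otimes G$, where $k[T]$ is the
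  ring of polynomial functions on $T$. The action
  $a:J\times\oJ^d\to\oJ^d$ induces a graded homomorphism
  \begin{displaymath}
    \alpha:G\longrightarrow k[T]\otimes G.
  \end{displaymath}
  Now $a$ is the automorphism $(L,F)\mapsto(L,L\otimes F)$, which
  fixes $(0,x)$, followed by the second projection. So $\alpha$ is the
  inclusion of the second factor followed by an automorphism, and it
  is faithfully flat. It is therefore enough to show that $E(N)$ is
  acyclic, where $N=\alpha(\oM)$.

  Regard $E(N)$ as a complex of graded free $G$-modules through the
  second factor. Reducing modulo $G_+$ corresponds to restricting to
  $J\times\{x\}$, where $a$ is the orbit map. By \ref{say:linear}, the
  reduction of $N$ is the matrix of $\mu_I$. Hence $E(N)\otimes_Gk$ is
  acyclic by \ref{lem:mu} and \ref{thm:onegeneric}. The subcomplexes
  $G_+^jE(N)$ filter $E(N)$ with acyclic quotients
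  \begin{displaymath}
    (G_+^j/G_+^{j+1})\otimes_k\big(E(N)\otimes_Gk\big).
  \end{displaymath}
  In each degree of the grading this filtration is finite. So $E(N)$
  is acyclic, and so is $E(\oM)$.

  Next, filter $E(M)$ by $F^jE_0=\fm^j$ and
  $F^jE_i=\fm^{j-p-i+1}E_i$ for $i\ge1$, where $\fm^l=A$ for $l\le0$.
  The associated graded complex is $E(\oM)$. Let $f\ne0$ be an element
  of order $j$ in the ideal of $W_d$. Write $f=\partial e$ with $e\in
  F^lE_1$ and $l$ as large as possible; necessarily $l\le j$. If
  $l<j$, the class of $e$ in $\gr^lE_1$ is a cycle, hence a boundary.
  We could then change $e$ by an element of $\partial E_2$ to put it
  in $F^{l+1}E_1$, against the choice of $l$. So $l=j$, and the
  initial form of $f$ lies in the ideal of maximal minors of $\oM$.
  Conversely, every nonzero maximal minor of $\oM$ is the initial form
  of the corresponding minor of $M$. This proves (i).

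  Thus $E(\oM)$ is a graded free resolution of $\gr\cO_{W_d,x}$ over
  $G$, and (ii) follows from \eqref{eq:numerator}. At $z=1$ the sum in
  (ii) equals $\binom{c+p-1}{p-1}=\binom{q}{p-1}$, which gives (iii).
\end{proof}

For $d=g-1$ we have $p=q$, and we obtain the formula of
Casalaina-Martin and Kass.

\begin{cor}\label{cor:cmk}
  For every integral curve $C$ and every point $x=[I]$ of its theta
  divisor,
  \begin{displaymath}
    \mult_x\Theta=h^0(I)\cdot\mult_x\oJ^{g-1}.
  \end{displaymath}
\end{cor}

\begin{exmp}
  Suppose $C$ is nodal and $I$ is not free at exactly $n$ nodes. Then
  $\oJ^{g-1}$ is formally a product of $n$ nodes and a smooth factor,
  and we recover the value $2^nh^0(I)$ of \cite{CMK12}.
\end{exmp}


\section{Singularities for reduced curves in general}
\label{sec:reduced}

We now allow $C$ to be reducible. Then $\Theta_I$ can be all of $J$,
so the first thing to settle is when it is a divisor. For nodal curves
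the answer is due to Beauville \cite{Bea77} and Alexeev \cite{Ale04},
and it stays the same in general.

\begin{defn}
  For a union of components $Y\subset C$, let $I_Y$ be the restriction
  of $I$ to $Y$ modulo torsion. We call $I$ {\em semistable\/} if
  $\chi(I)=0$ and $\chi(I_Y)\ge0$ for all $Y$.
\end{defn}

On an integral curve every sheaf with $\chi=0$ is semistable. On any
curve, semistability is preserved by tensoring with $L\in J$.

\begin{lem}\label{lem:semistable}
  Let $\chi(I)=0$. Then $\Theta_I\ne J$ if and only if $I$ is
  semistable.
\end{lem}
\begin{proof}
  If $L\notin\Theta_I$ then $H^1(I\otimes L)=0$. Hence
  $H^1(I_Y\otimes L)=0$, and $\chi(I_Y)=\chi(I_Y\otimes L)\ge0$.

  Conversely, let $I$ be semistable. Take an effective divisor $H$ in
  the smooth locus, so ample that $H^1$ vanishes for $I(H)$ and for
  the kernels of all the maps $I(H)\to I_Y(H)$. Let $n_i$ be its
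  degree on $C_i$. Then $V=H^0(I(H))$ has dimension $\sum n_i$. Let
  $\Lambda_i\subset V^*$ be the set of evaluations at points of $U_i$.
  For every $Y$, the sets $\Lambda_i$ with $C_i\subset Y$ together
  span the subspace $H^0(I_Y(H))^*$, whose dimension is
  \begin{displaymath}
    \chi(I_Y)+\sum_{C_i\subset Y}n_i\ \ge\ \sum_{C_i\subset Y}n_i .
  \end{displaymath}
  Rado's theorem \cite{Rad42} says that finitely many sets of vectors
  have linearly independent representatives if any $j$ of them span a
  space of dimension $\ge j$, for all $j$. Apply it to the family with
  $n_i$ copies of each $\Lambda_i$. We get a divisor $D$ with $n_i$
  points on $U_i$ such that $H^0(I(H-D))=0$. So $\cO(H-D)$ is a point
  of $J$ outside $\Theta_I$.
\end{proof}

\begin{exmp}
  Even for a semistable sheaf the determinant of $\mu_I$ can be zero.
  Let $C$ be two elliptic curves meeting in one node $o$, and let $I$
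  be the line bundle that restricts to $\cO(o)$ on $C_1$ and to $\cO$
  on $C_2$. Then $h^0(I)=1$. On the other hand, $\Theta_I$ is the
  union of the two axes in $J=C_1\times C_2$, so $m(I)=2$.
\end{exmp}

So for reducible curves the tangent cone cannot be read off from
$\mu_I$. We use instead the following inequality. The identity in its
proof is a form of Fay's trisecant identity \cite{Fay73}.

\begin{lem}\label{lem:fay}
  Let $I$ be semistable and let $x,y,w$ be distinct points of the same
  $U_i$. Then
  \begin{displaymath}
    m\big(I(x-w)\big)+m\big(I(w-y)\big)+1\ \ge\
    m(I)+m\big(I(x-y)\big).
  \end{displaymath}
\end{lem}
\begin{proof}
  Let $R$ be the local ring of $J\times U_i$ at $(0,w)$. It is
  regular, so the order of vanishing is a valuation on it. Besides the
  constant sections $x,y,w$, the curve $C_R$ has a tautological
  section $w'$, which comes from the factor $U_i$ and specializes to
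  $w$. If $z$ is a local parameter of $C$ at $w$, then $z(w')\in R$
  has order $1$.

  Choose an effective divisor $H'$ in the smooth locus, away from
  $x,y,w$, such that $H^1(I(H))=0$ for $H=H'+x+w$. Let $\cF$ be the
  pullback of $I(H)\otimes\cP$ to $C_R$. Then $H^1(\cF)=0$, and
  $V=H^0(\cF)$ is free of rank $n=\deg H$. For a relative effective
  divisor $D$ of degree $n$ in the smooth locus, the restriction map
  \begin{equation}\label{eq:restriction}
    V\longrightarrow H^0(\cF|_D)
  \end{equation}
  is a square matrix with cokernel $H^1(\cF(-D))$. Its determinant is
  therefore an equation of $\Theta(\cF(-D))$.

  Trivialize $\cF$ near the points $x,y,w$ of the closed fiber. This
  gives evaluation maps $\ev_a\in V^*$ for $a=x,y,w,w'$. Let
  $\lambda_1,\dots,\lambda_{n-2}\in V^*$ be the coordinates of the
  restriction to $H'$, and put
  \begin{displaymath}
    [a,b]=\lambda_1\wedge\dots\wedge\lambda_{n-2}\wedge\ev_a\wedge\ev_b
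    \ \in\ \textstyle\bigwedge^nV^*\simeq R .
  \end{displaymath}
  These determinants satisfy the Pl\"ucker relation
  \begin{equation}\label{eq:plucker}
    [x,y]\,[w,w']=[x,w]\,[y,w']-[x,w']\,[y,w].
  \end{equation}

  Compare $[a,b]$ with \eqref{eq:restriction} for $D=H'+a+b$. If
  $\{a,b\}\ne\{w,w'\}$, the two sections are disjoint, and $[a,b]$ is
  an equation of the theta divisor of the family
  $I\otimes\cP(x+w-a-b)$. For the remaining pair there is an extra
  factor $z(w')$. Indeed, this is the determinant of
  $\cO_{w+w'}\to\cO_w\oplus\cO_{w'}$ in the basis $1,z$.

  Let $F$ be the closed fiber of one of these six families. The family
  is then the pullback of $F\otimes\cP$ by one of the two maps
  \begin{displaymath}
    J\times U_i\to J,\qquad
    (L,w')\mapsto L\quad\text{or}\quad(L,w')\mapsto L(w-w').
  \end{displaymath}
  Both maps are smooth, so they preserve orders of vanishing. We find
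  \begin{align*}
    &\ord[x,w]=\ord[x,w']=m(I),
    &&\ord[x,y]=m\big(I(w-y)\big),\\
    &\ord[y,w]=\ord[y,w']=m\big(I(x-y)\big),
    &&\ord[w,w']=m\big(I(x-w)\big)+1 .
  \end{align*}
  It remains to compare the orders of the two sides of
  \eqref{eq:plucker}.
\end{proof}

\begin{cor}\label{cor:drop}
  If $I$ is semistable, then $m(I(x-y))\ge m(I)-1$ for all $x,y$ in
  the same $U_i$.
\end{cor}
\begin{proof}
  The function $m(I(x-y))$ on the irreducible variety $U_i\times U_i$
  is finite and upper semicontinuous. So it takes its minimum $m'$ on
  a dense open set. For general $x,y,w$ the lemma reads $2m'+1\ge
  m(I)+m'$.
\end{proof}

\begin{lem}\label{lem:squarefree}
  Choose smooth points $x_1,\dots,x_g$ of $C$ such that
  $u_{x_1},\dots,u_{x_g}$ is a basis of $T$. Let $t_1,\dots,t_g$ be
  local coordinates at $0\in J$ whose differentials form the dual
  basis. Then for every semistable $I$, the initial form $P$ of
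  $\theta_I$ has degree $\le1$ in each $t_j$.
\end{lem}
\begin{proof}
  Put $m=m(I)=\deg P$. We may assume $m\ge2$. Let $x=x_j$, and let $z$
  be the local parameter at $x$ used to define $u_x$. Near $(0,x)\in
  J\times C$ consider the function
  \begin{displaymath}
    \Phi(L,y)=\theta_I\big(L(x-y)\big).
  \end{displaymath}
  Its initial form is $P(t+zu_x)=P(t_1,\dots,t_j+z,\dots,t_g)$. By
  \ref{cor:drop}, for each point $y$ near $x$ the function
  $\Phi(\,\cdot\,,y)$ vanishes at $0$ to order $\ge m-1$. Since $C$ is
  reduced, this means that $\Phi\in(t_1,\dots,t_g)^{m-1}$. Hence no
  monomial of total degree $m$ in $\Phi$ is divisible by $z^2$, and
  $P$ has degree $\le1$ in $t_j$.
\end{proof}

To get from here to discrepancies we degenerate to a monomial. This
device is well known. See \cite{Knu09} for its use in Frobenius
splitting, and \cite{BMW24} for the singularities of square-free
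polynomials.

\begin{lem}\label{lem:lc}
  Let $t_1,\dots,t_g$ be local coordinates at a point $0$ of a smooth
  variety $X$. Let $\theta$ be a function of order $m<\infty$ at $0$
  whose initial form has degree $\le1$ in each $t_j$. Then
  $(X,\operatorname{div}\theta)$ is log canonical near $0$, and every
  divisor over $X$ with center $\{0\}$ has log discrepancy $\ge g-m$.
\end{lem}
\begin{proof}
  Give $t_j$ the weight $w_j=2^{g+1}+2^j$. The square-free monomials
  of degree $m$ have distinct weights, all smaller than the weight of
  any monomial of higher degree. So $\theta$ has a unique monomial of
  lowest weight. After renumbering the variables and scaling $\theta$,
  it is $t_1\cdots t_m$. The lowest term of
  \begin{displaymath}
    f=\theta\,t_{m+1}\cdots t_g
  \end{displaymath}
  is then $t_1\cdots t_g$. Each $t_j$ has order $\ge1$ along a divisor
  with center $\{0\}$. So both assertions follow once we know that
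  $(X,\operatorname{div}f)$ is log canonical near $0$.

  Suppose $\chr k=p>0$. For every power $q$ of $p$ the lowest term of
  $f^{q-1}$ is $(t_1\cdots t_g)^{q-1}$, so
  $f^{q-1}\notin(t_1^q,\dots,t_g^q)$. By Fedder's criterion the pair
  is $F$-pure at $0$, and an $F$-pure pair is log canonical; see
  \cite[\S\S2--3]{HW02} for both facts.

  Suppose $\chr k=0$. Shrink $X$ so that $t:X\to\bA^g$ is \'etale and
  only $0$ maps to the origin. Let $\mathcal X$ be the base change of
  $X$ by the map
  \begin{displaymath}
    \bA^g\times\bA^1\to\bA^g,\qquad
    (\tau,s)\mapsto(s^{w_1}\tau_1,\dots,s^{w_g}\tau_g).
  \end{displaymath}
  It is smooth over $\bA^1$, and its fiber over $s=0$ is $\bA^g$. The
  function $\tilde f=s^{-\sum w_j}f$ is regular on $\mathcal X$ and
  restricts to $\tau_1\cdots\tau_g$ on this fiber. By
  \ref{say:inversion}, $(\mathcal X,\operatorname{div}\tilde f)$ is
  log canonical near the fiber, and hence at a general point of the
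  line $\tau=0$. Over $s\ne0$ this pair is
  $(X,\operatorname{div}f)\times\bG_m$ and the line is
  $\{0\}\times\bG_m$. The claim follows.
\end{proof}

We can now prove the analog for $J$ of the theorems of Koll\'ar and of
Ein and Lazarsfeld.

\begin{thm}\label{thm:main}
  Let $C$ be any reduced connected projective curve and $I$ a
  semistable sheaf on it. Then
  \begin{enumerate}
  \item the pair $(J,\Theta_I)$ is log canonical;
  \item every divisor over $J$ whose center is a point $L$ has log
    discrepancy at least $g-\mult_L\Theta_I$;
  \item every irreducible component of $\Theta_I$ is normal;
  \item if $\chr k=0$, every irreducible component of $\Theta_I$ has
    rational singularities.
  \end{enumerate}
  If $C$ is integral, then no two components of $\Theta_I$ meet, so
  {\rm(iii)} and {\rm(iv)} hold for $\Theta_I$ itself.
\end{thm}
\begin{proof}
  Parts (i) and (ii) follow from \ref{lem:squarefree} and
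  \ref{lem:lc}, applied to all the sheaves $I\otimes L$.

  For an irreducible closed subset $Z\subsetneq J$, let $m_Z$ be the
  multiplicity of $\Theta_I$ at a general point of $Z$. By (i), applied
  to the blow-up of $Z$,
  \begin{equation}\label{eq:codim}
    m_Z\le\operatorname{codim}Z .
  \end{equation}
  In particular $\Theta_I$ is reduced. Write the group law of $J$
  additively. The points $x-y$ with $x,y$ in the same $U_i$ generate
  $J$, so they cannot all preserve $Z$. Hence for some $i$ the
  irreducible set
  \begin{displaymath}
    Z'=\overline{Z+(U_i-U_i)}
  \end{displaymath}
  is strictly larger than $Z$. By \ref{cor:drop},
  \begin{equation}\label{eq:spread}
    m_{Z'}\ge m_Z-1 .
  \end{equation}

  Let $B$ be a component of $\Theta_I$. It is a hypersurface in a
  smooth variety, so for (iii) we must show that it is smooth in
  codimension $1$. Suppose it is singular along some $Z$ of
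  codimension $2$ in $J$. By \eqref{eq:codim} we have $m_Z=2$, and no
  other component of $\Theta_I$ contains $Z$. By \eqref{eq:spread},
  $Z'\subset\Theta_I$, and so $Z'=B$. For $x\in U_i$ put
  $Z_x=\overline{Z+(x-U_i)}$. These sets are irreducible, lie between
  $Z$ and $B$, and satisfy $Z_{x'}=Z_x+(x'-x)$. They are not all equal
  to $Z$, because their union is dense in $B$. As they have the same
  dimension, they are all equal to $B$. Thus $B$ is invariant under
  all the translations $x'-x$. Its singular locus is then invariant
  too, and so contains the dense subset $Z+(U_i-U_i)$ of $B$. This is
  impossible, and (iii) is proved.

  For (iv) it is enough to show that $(J,B)$ is purely log terminal.
  Then $B$ is log terminal \cite[5.50]{KM98} and has rational
  singularities \cite[5.22]{KM98}. Suppose instead that some divisor
  $E$ over $J$, with center $Z$ of codimension $c\ge2$, has log
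  discrepancy $\le0$ for $(J,B)$. By (i), its log discrepancy for
  $(J,\Theta_I)$ is $0$, and no other component of $\Theta_I$ contains
  $Z$.

  Take a log resolution of $(J,\Theta_I)$ on which $E$ appears, and
  let $E^\circ\subset E$ be the complement of the other components of
  the crepant boundary. The fiber of $E^\circ$ over a general point
  $L\in Z$ is smooth, of codimension $\dim Z+1$ in the resolution.
  Blowing up a component of this fiber gives a divisor with center $L$
  and log discrepancy $\dim Z=g-c$. (If $Z$ is a point, take $E$
  itself.) By (ii) and \eqref{eq:codim}, we get $m_Z=c$.

  Now \eqref{eq:spread} and \eqref{eq:codim} give
  \begin{displaymath}
    c-1\le m_{Z'}\le\operatorname{codim}Z'\le c-1 .
  \end{displaymath}
  So $Z'$ has codimension $c-1$, and again the multiplicity equals the
  codimension. After $c-2$ such steps we reach a subvariety of
  codimension $2$ which contains $Z$ and along which $\Theta_I$ has
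  multiplicity $2$. Since it contains $Z$, it lies on no component
  other than $B$. Therefore $B$ is singular along it, contradicting
  (iii).

  Finally, let $C$ be integral. By \ref{lem:mu} and
  \ref{thm:onegeneric}, the initial form of $\Theta_I$ at any of its
  points $L$ is the irreducible polynomial $\det\mu_{I\otimes L}$. So
  only one component passes through $L$.
\end{proof}

\begin{rem}
  For integral curves, normality and rationality can also be
  approached through the Abel map, as in \cite{Kem73}. That method
  relies on lemma \ref{lem:mu}, which fails for reducible curves.
\end{rem}


\section{Examples of log canonical pairs}
\label{sec:examples}

Theorem \ref{thm:main} describes the theta divisor along one orbit at
a time. We now pass from the orbits to a space on which the group
acts.

\begin{defn}
  Let $\mathcal G\to S$ be a smooth group scheme of finite type over a
  variety, acting on an $S$-scheme $Y$ of finite type. An effective
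  Cartier divisor $D$ on $Y$ is {\em of theta type\/} if the following
  holds for every point $y\in Y$, with image $s\in S$. The pair formed
  by $\mathcal G_s$ and the pullback of $D$ under the orbit map of $y$
  is isomorphic to $(J,\Theta_I)$, for some curve and some semistable
  sheaf $I$.
\end{defn}

The basic example is the theta divisor on the relative compactified
Jacobian of a family of integral curves. The pullback of a divisor of
theta type by an equivariant birational morphism of varieties is again
of theta type.

\begin{thm}\label{thm:pairs}
  Assume $\chr k=0$. Let $D\subset Y$ be of theta type, and let
  $\Delta$ be a $\mathcal G$-invariant $\bQ$-divisor on $Y$. If
  $(Y,\Delta)$ is log canonical (resp.\ semi log canonical), then so
  is $(Y,\Delta+D)$.
\end{thm}
\begin{proof}
  Put $X=\mathcal G\times_SY$. The action $a$ and the projection $\pi$
  are smooth surjective maps $X\to Y$, and invariance means that
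  $a^*\Delta=\pi^*\Delta$. Both properties can be checked after a
  smooth surjective pullback. Pulling back by $a$, we are left with
  the pair $(X,\pi^*\Delta+a^*D)$.

  Suppose first that $Y$ is normal. Take a log resolution $f:Y'\to Y$
  of $(Y,\Delta)$ and write $K_{Y'}+\Delta'=f^*(K_Y+\Delta)$. Let
  $\pi':X'\to Y'$ be the base change of $\pi$, and let $D'$ be the
  pullback of $a^*D$ to $X'$. Near a point $y'\in Y'$ choose
  coordinate hyperplanes $H_1,\dots,H_n$, where $n=\dim Y'$, such that
  $\Delta'\le\sum H_j$. The divisors $\pi'^*H_j$ cut out the fiber of
  $\pi'$ over $y'$. This fiber together with the restriction of $D'$
  is a pair $(J,\Theta_I)$, which is log canonical by \ref{thm:main}.
  Applying \ref{say:inversion} $n$ times, we see that
  $(X',\sum\pi'^*H_j+D')$ is log canonical near the fiber. Since $y'$
  is arbitrary, all log discrepancies of $(X',\pi'^*\Delta'+D')$ are
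  $\ge0$. This pair is crepant to $(X,\pi^*\Delta+a^*D)$, so we are
  done.

  In the semi log canonical case, the normalization of $X$ and its
  conductor are the pullbacks by $\pi$ of those of $Y$. Apply the
  previous paragraph to the normalization of $Y$, with the conductor
  added to $\Delta$. The resulting pair is log canonical. In
  particular $a^*D$ contains no component of the conductor, and
  $(X,\pi^*\Delta+a^*D)$ is semi log canonical.
\end{proof}

For an integral nodal curve this says that $(\oJ^{g-1},\Theta)$ is
semi log canonical, which is known from \cite{Ale96,Ale04}. With worse
singularities $\oJ^{g-1}$ need not be semi log canonical; the cuspidal
cubic is an example. But the theta divisor never adds to the failure.

\begin{cor}
  Assume $\chr k=0$. Let $Y\to S$ be the compactified Jacobian of
  degree $g-1$ of a flat projective family of integral curves over a
  smooth curve, let $\Theta$ be its theta divisor, and let $Y_0$ be a
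  fiber. Assume that $Y$ is normal and $K_Y$ is $\bQ$-Cartier. Then
  for every rational $c\ge0$, the pair $(Y,cY_0+\Theta)$ is log
  canonical if and only if $(Y,cY_0)$ is.
\end{cor}
\begin{proof}
  The relative generalized Jacobian acts on $Y$ and preserves $Y_0$,
  and $\Theta$ is of theta type. So one direction is \ref{thm:pairs}.
  The other holds because $\Theta$ is effective and Cartier.
\end{proof}

We finish with a case in which $J$ is entirely unipotent.

\begin{cor}
  Let $\lambda=(\lambda_1\ge\dots\ge\lambda_n>0)$ be a partition and
  $N\ge\lambda_1+n$. In the affine space with coordinates
  $h_1,\dots,h_{N-1}$ consider the Schur function
  \begin{displaymath}
    s_\lambda=\det(h_{\lambda_i-i+j})_{1\le i,j\le n},
    \qquad h_0=1,\quad h_l=0\text{ for }l<0 .
  \end{displaymath}
  The hypersurface $s_\lambda=0$ is normal, the pair
  $(\bA^{N-1},\operatorname{div}s_\lambda)$ is log canonical, and in
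  characteristic $0$ the hypersurface has rational singularities.
\end{cor}
\begin{proof}
  Let $\nu:\bP^1\to C$ be the pinching which replaces the local ring
  at $z=0$ by $k+z^N\cO_{\bP^1,0}$. Then $J$ is the group of
  polynomials $h=1+h_1z+\dots+h_{N-1}z^{N-1}$ modulo $z^N$. To $h$
  corresponds the line bundle $L_h\subset\nu_*\cO$ which is generated
  by $h^{-1}$ at the singular point and equals $\nu_*\cO$ elsewhere.

  Put $b_i=\lambda_i+n-i$. Let $I\subset\nu_*\cO((n-1)\infty)$ be the
  subsheaf of functions in whose Taylor series at $0$ the monomials
  $z^{b_1},\dots,z^{b_n}$ do not occur. It has $\chi(I)=0$. The sheaf
  $I\otimes L_h$ consists of the sections $f$ of
  $\nu_*\cO((n-1)\infty)$ for which $hf$ satisfies these $n$
  conditions. So the cohomology of the family is computed by the
  matrix of the coefficients of $z^{b_i}$ in $hz^{n-j}$, which is
  $(h_{\lambda_i-i+j})$. Therefore
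  $\Theta_I=\operatorname{div}s_\lambda$, and \ref{thm:main} applies.
\end{proof}


\begin{thebibliography}{BMW24}

\bibitem[AK80]{AK80}
A.~Altman and S.~Kleiman, {\em Compactifying the Picard scheme}, Adv.
  Math. {\bf 35} (1980), 50--112.

\bibitem[Ale96]{Ale96}
V.~Alexeev, {\em Log canonical singularities and complete moduli of
  stable pairs}, Preprint (1996), arXiv:alg-geom/9608013.

\bibitem[Ale04]{Ale04}
V.~Alexeev, {\em Compactified Jacobians and Torelli map}, Publ. Res.
  Inst. Math. Sci. {\bf 40} (2004), 1241--1265.

\bibitem[Bea77]{Bea77}
A.~Beauville, {\em Prym varieties and the Schottky problem}, Invent.
  Math. {\bf 41} (1977), 149--196.

\bibitem[BMW24]{BMW24}
D.~Bath, M.~Musta\c{t}\u{a}, and U.~Walther, {\em Singularities of
  square-free polynomials}, Preprint (2024).

\bibitem[Cap09]{Cap09}
L.~Caporaso, {\em Geometry of the theta divisor of a compactified
  Jacobian}, J. Eur. Math. Soc. {\bf 11} (2009), 1385--1427.

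\bibitem[CMK12]{CMK12}
S.~Casalaina-Martin and J.~L. Kass, {\em A Riemann singularity theorem
  for integral curves}, Amer. J. Math. {\bf 134} (2012), 1143--1165.

\bibitem[Eis05]{Eis05}
D.~Eisenbud, {\em The geometry of syzygies}, Graduate Texts in
  Mathematics, vol.~229, Springer, 2005.

\bibitem[EL97]{EL97}
L.~Ein and R.~Lazarsfeld, {\em Singularities of theta divisors and the
  birational geometry of irregular varieties}, J. Amer. Math. Soc.
  {\bf 10} (1997), 243--258.

\bibitem[Fay73]{Fay73}
J.~Fay, {\em Theta functions on Riemann surfaces}, Lecture Notes in
  Mathematics, vol.~352, Springer, 1973.

\bibitem[HW02]{HW02}
N.~Hara and K.-i.~Watanabe, {\em F-regular and F-pure rings vs.\ log
  terminal and log canonical singularities}, J. Algebraic Geom.
  {\bf 11} (2002), 363--392.

\bibitem[Kaw07]{Kaw07}
M.~Kawakita, {\em Inversion of adjunction on log canonicity}, Invent.
  Math. {\bf 167} (2007), 129--133.

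\bibitem[Kem73]{Kem73}
G.~Kempf, {\em On the geometry of a theorem of Riemann}, Ann. of Math.
  {\bf 98} (1973), 178--185.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, {\em Birational geometry of algebraic
  varieties}, Cambridge University Press, 1998.

\bibitem[Knu09]{Knu09}
A.~Knutson, {\em Frobenius splitting, point-counting, and
  degeneration}, Preprint (2009), arXiv:0911.4941.

\bibitem[Kol95]{Kol95}
J.~Koll\'ar, {\em Shafarevich maps and automorphic forms}, Princeton
  University Press, 1995.

\bibitem[Kol13]{Kol13}
J.~Koll\'ar, {\em Singularities of the minimal model program},
  Cambridge University Press, 2013.

\bibitem[Rad42]{Rad42}
R.~Rado, {\em A theorem on independence relations}, Quart. J. Math.
  Oxford {\bf 13} (1942), 83--89.

\end{thebibliography}
\end{document}
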